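\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\nt}[1]{\|#1\|_{\T}}

\title{Exact asymptotics of quasiperiodic eigenfunctions at all phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the exponential asymptotics of every eigenfunction of the supercritical almost Mathieu operator, and of the corresponding transfer matrices, with no arithmetic condition on the frequency or the phase. The same holds for all even analytic potentials at energies of acceleration one. The upper and lower bounds match except near sites where two explicit terms have the same size. We show that these terms can really cancel, and that the monotone envelopes obey an exact law without exceptions. We also prove, for supercritical Type I operators with or without symmetry, the conjecture of Jitomirskaya and Liu that their asymptotics are universal.
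\end{abstract}
\maketitle

\section{Introduction}

Since the work of Azbel \cite{az}, the states of a lattice electron in a magnetic field have been expected to reflect the arithmetic of the flux. The model is
\[
(H_\theta u)(n)=u(n+1)+u(n-1)+v(\theta+n\alpha)u(n)
\]
with $v(x)=2\lambda\cos2\pi x$, the almost Mathieu operator (AMO). In this paper $v$ is any real analytic function on $\T=\mathbb R/\Z$ and $\alpha$ is irrational, with continued fraction denominators $q_n$. Frequency and phase resonances are measured by
\[
\beta=\limsup_{|j|\to\infty}\frac{-\ln\nt{j\alpha}}{|j|},\qquad
\delta=\limsup_{|j|\to\infty}\frac{-\ln\nt{2\theta+j\alpha}}{|j|}.
\]

Jitomirskaya and Liu \cite[Theorem 2.1]{JL18} found explicit functions that give the eigenfunctions and transfer matrices of the AMO up to factors $e^{o(k)}$. They assume that $\ln|\lambda|>\beta$ and that $\theta$ is Diophantine with respect to $\alpha$, and they note that their formulas fail when $\delta>0$. In \cite{JL24} they treated the opposite case, of Diophantine $\alpha$ and $\ln|\lambda|>\delta$.

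When both kinds of resonances are present, even the spectral type was settled only recently. For $2\theta\in\alpha\Z+\Z$ the transition is at $\ln|\lambda|=2\beta$, by Liu \cite{Liu25,Liu26}. For all $\alpha$ and $\theta$, Jitomirskaya and Liu \cite{JL26} and He, Wang and You \cite{HWY} located it at $\ln|\lambda|=R$, where $R$ is the decay exponent of a product of sines. These theorems give localization, but not the shape of the eigenfunctions.

Here we determine that shape. Two effects appear that are absent when there is only one kind of resonance. A strong resonance sends an \emph{echo} back to the weaker ones, where it may exceed the amplitude arriving directly. Moreover, the echo may cancel the direct amplitude.

It was also conjectured in \cite{JL18} that the asymptotics found there hold for general analytic potentials and almost every phase, with $\ln|\lambda|$ replaced by the Lyapunov exponent $L(E)$. At energies of acceleration one, localization for $L(E)>\beta$ and almost every phase is known, by Han \cite{Han} for even $v$ and by Ge and Jitomirskaya \cite{GJ} in general. An extension of the phase transition of \cite{JL24} to this class is reported in \cite[Section 1.1]{GJ}. For Diophantine $\alpha$, localization with Lyapunov decay is now known at any acceleration \cite{Sup}. We prove the conjectured asymptotics for supercritical Type I operators and all $\alpha$.

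Our proof reduces the eigenvalue equation to a three-term recurrence on the resonant sites. Its coefficients are analytic in the phase, and translates of the eigenfunction solve it exactly at known phases. This determines the coefficients up to factors $1+o(1)$, so upper and lower bounds come together.

Several ingredients are borrowed. The sine product and the arrangement of resonances in two arithmetic progressions are from \cite{JL26,HWY}. The use of the eigenfunction to bound determinants from above appears in \cite{Liu25,JL26}. Lemma \ref{count} is a contour integral version of the interpolation argument of \cite{J99,AJ}, with the acceleration in place of the degree, as in \cite{HS,Han}. The two lemmas closest to existing literature are proved in the appendices.

\section{Main results}\label{main}

Let $A_k(x)=A(x+(k-1)\alpha)\cdots A(x)$ and $A_{-k}(x)=A_k(x-k\alpha)^{-1}$, where
\[
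A(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\qquad
L(E,y)=\lim_{k\to\infty}\frac1k\int_\T\ln\|A_k(x+iy)\|\,dx .
\]
Write $A_k=A_k(\theta)$ and $L=L(E)=L(E,0)$. The acceleration is the right derivative of $L(E,y)/2\pi$ at $y=0$, and it is an integer \cite{Av}. Let $\mathcal S$ be the set of real $E$ with $L(E)>0$ and acceleration one. It contains the whole spectrum for the AMO with $|\lambda|>1$, where $L=\ln|\lambda|$, and for its small analytic perturbations.

Put $\gamma=0$ if $2\theta\in\alpha\Z+\Z$, and $\gamma=2\theta$ otherwise. For $k\ge0$ define
\[
d(j)=|2\sin\pi j\alpha|\,|2\sin\pi(\gamma+j\alpha)|,\qquad
\Pi(\pm k)=e^{Lk}\prod_{j=1}^kd(\pm j).
\]
The threshold of \cite{JL26,HWY} is $R=\limsup_{|k|\to\infty}(L-|k|^{-1}\ln\Pi(k))$. It does not depend on $E$. It equals $\beta$ if $\delta=0$, and $2\beta$ if $\gamma=0$.

For $m\ge1$ let $\Xi(m)=\Pi(m-1)\Pi(m)$. Write $m\succeq l$ if $d(m)\le d(j)$ for all $j$ between $l$ and $m$, endpoints included. Define
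\begin{align*}
f(k)&=\max\Big\{e^{-L|k-l|}\frac{\Pi(l-1)}{\Xi(m)}:\ 1\le l\le2k,\ l\le m\le3l,\ m\succeq l\Big\},\\
g(k)&=\max\Big\{e^{-L|k-l|}\frac{\Xi(m)}{\Pi(l)}:\ 1\le m\le l\le2k,\ m\succeq l\Big\}.
\end{align*}
The terms with $m=l$ are the direct terms, and the others are the echoes.

Call $l\geq1$ an \emph{$\varepsilon$-tie} if $d(l)\le e^{-\varepsilon l}$ and there is $m\ne l$ with $1\le m\le3l$, $m\succeq l$ and
\[
d(l)^\varepsilon\le\Xi(m)/\Xi(l)\le d(l)^{-\varepsilon}.
\]
Let $\chi_\varepsilon(k)$ be the infimum of $1$ and of the numbers $d(l)e^{2L|k-l|}$, over all $\varepsilon$-ties $l$. Thus $\chi_\varepsilon(k)=1$ unless $k$ is within $\frac1{2L}\ln\frac1{d(l)}$ of a tie $l$.

For a real solution $\phi$ of $H_\theta\phi=E\phi$, let $U(k)=(\phi(k),\phi(k-1))^T$.

\begin{theorem}\label{T1}
Let $v$ be even, $\alpha$ any irrational, $\theta$ any phase, and $E\in\mathcal S$. Let $\phi\ne0$ solve $H_\theta\phi=E\phi$. Suppose either that $\phi\in\ell^2$, or that $L>R$ and $\phi$ is polynomially bounded. Then for any $\varepsilon>0$ and all large $k$,
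\begin{align}
\chi_\varepsilon(k)f(k)e^{-3\varepsilon k}&\le\|U(k)\|\le f(k)e^{\varepsilon k},\label{asU}\\
\chi_\varepsilon(k)g(k)e^{-3\varepsilon k}&\le\|A_k\|\le g(k)e^{\varepsilon k}.\label{asA}
\end{align}
If $\beta=0$, or $\delta=0$, or $\gamma=0$, the factor $\chi_\varepsilon$ can be omitted.
\end{theorem}

Here and below, the same holds for $U(-k)$ and $A_{-k}$ with $\gamma$ replaced by $-\gamma$.

The cases $\delta=0$ and $\beta=0$ recover the asymptotics of \cite{JL18} and \cite{JL24}. The theorem also covers the eigenfunctions that can exist on the transition line $L=R$ \cite{AJZ}.

For an example of an echo, suppose that $0<p<q$ and that $\nt{q\alpha}\ll\nt{2\theta+p\alpha}$ are both exponentially small in $q$. Then, up to $e^{o(q)}$,
\[
f(p)=\frac1{\Pi(p)}\max\Big\{1,\frac{e^{-2L(q-p)}}{\nt{q\alpha}\nt{2\theta+p\alpha}}\Big\},
\]
and there is a tie when the two entries are equal. Ties do not affect the envelopes.

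\begin{theorem}\label{T2}
Under the conditions of Theorem \ref{T1} we have $L\ge R$ and
\[
\max_{0\le j\le k}\|A_j\|=e^{o(k)}\max_{0\le j\le k}\Pi(j),\qquad
\liminf_{|k|\to\infty}\frac{-\ln\|U(k)\|}{|k|}=L-R.
\]
If $L>R$, then also $\sup_{j\ge k}\|U(j)\|=e^{o(k)}\sup_{j\ge k}\Pi(j)^{-1}$.
\end{theorem}

As a consequence, the transition of \cite{JL26,HWY} extends beyond the cosine.

\begin{corollary}\label{C}
For even $v$ and all $\alpha,\theta$, the operator $H_\theta$ has Anderson localization on $\{E\in\mathcal S:L(E)>R\}$, with decay rate exactly $L(E)-R$. Its spectrum in $\{E\in\mathcal S:L(E)<R\}$ is purely singular continuous.
\end{corollary}

One would like to drop $\chi_\varepsilon$ altogether. This is impossible: the full loss $d(p)$ that it allows at a site $p$ does occur.

\begin{theorem}\label{T3}
Consider the AMO with $0<100\beta<\ln\lambda$. For a dense set of $\theta$ we have $L>R$, and there are an eigenfunction and a sequence $p\to\infty$ with
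\[
d(p)\le e^{-\beta p/3},\qquad \|U(p)\|\le d(p)f(p)e^{o(p)}.
\]
\end{theorem}

Finally we remove the symmetry. Let $f_0,g_0$ be the functions of \cite[Theorem 2.1]{JL18} with $\ln|\lambda|$ replaced by $L(E)$.

\begin{theorem}\label{T4}
Let $v$ be any real analytic potential. Let $S\subset\{E\in\mathcal S:L(E)>\beta\}$ be a Borel set on which the density of states measure is absolutely continuous. Then for almost every $\theta$, every eigenfunction with eigenvalue in $S$ satisfies
\[
\|U(k)\|=f_0(|k|)e^{o(k)},\qquad\|A_k\|=g_0(|k|)e^{o(k)}.
\]
\end{theorem}

By \cite[Theorem 1.2]{GJ}, the density of states is absolutely continuous for every non-critical Type I operator, in particular whenever the spectrum lies in $\mathcal S$. For these operators Theorem \ref{T4} is the conjecture of \cite{JL18} for the asymptotics.

\begin{remark}
We do not treat higher acceleration. The hypothesis on the acceleration cannot simply be deleted, since $v=2\lambda\cos4\pi x$ is governed by $2\alpha$ and not by $\alpha$. For non-even $v$, Theorem \ref{T4} covers only almost every phase.
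\end{remark}

Section \ref{prel} locates the resonant sites. Section \ref{zero} derives the recurrence, and Section \ref{chain} solves it. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{proof}, Theorem \ref{T3} in Section \ref{interf}, and Theorem \ref{T4} in Section \ref{noneven}.

\section{Preliminaries}\label{prel}

We prove Theorems \ref{T1} and \ref{T2} in a slightly wider setting. Fix $E\in\mathcal S$, phases $\theta^+=\theta$ and $\theta^-$, and nonzero real solutions $\phi^+=\phi$ and $\phi^-$ of $H_{\theta^\pm}\phi^\pm=E\phi^\pm$. We are in one of two situations:
\begin{itemize}
\item[(a)] $v$ is even, $\theta^-=-\theta$, $\phi^-(j)=\phi(-j)$, and $\gamma$ is as above;
\item[(b)] $v$ is arbitrary and $\gamma:=\theta^+-\theta^-\notin\alpha\Z+\Z$. Here $\delta$ is defined with $\gamma$ in place of $2\theta$.
\end{itemize}
We assume one of two hypotheses:
\begin{itemize}
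\item[(H1)] (a) holds and $\phi\in\ell^2$;
\item[(H2)] $L>R$ and $\phi^\pm$ are polynomially bounded.
\end{itemize}
Normalize so that $\phi^\pm(\nu^\pm)=1$ for some $\nu^\pm\in\{0,1,-1\}$, with $\nu^-=-\nu^+$ in case (a). Put $\mu=2$ if $\gamma=0$, and $\mu=1$ otherwise. The reflection $n\mapsto-n$ replaces $v(x)$ by $v(-x)$ and $\gamma$ by $-\gamma$, so it suffices to treat $k>0$.

By \cite{Av} there is $h>0$ such that $L(E,y)=L+2\pi|y|$ for $|y|\le h$. The uniform upper bound of \cite{Fu} and the three lines theorem give
\begin{equation}\label{up}
\|A_n(x+iy)\|\le e^{(L+2\pi|y|)|n|+o(n)}\quad\text{uniformly for }x\in\T,\ |y|\le h.
\end{equation}
By Cauchy's estimate, each fixed derivative of $A_n$ is at most $e^{L|n|+o(n)}$ for $|y|\le1/|n|$.

Let $P_s(b,a)$ be the value at $b$ of the solution at phase $\theta+s$ that equals $0$ at $a$ and $1$ at $a+1$. Up to sign, these are the entries of the transfer matrices. Every solution $\varphi$ at phase $\theta+s$ satisfies
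\begin{equation}\label{three}
\varphi(j)P_s(b,a)=\varphi(b)P_s(j,a)+\varphi(a)P_s(b,j).
\end{equation}
We write $\Phi(k)=(\varphi(k),\varphi(k-1))^T$.

\begin{lemma}\label{apriori}
There is $C$ with $d(j)\ge e^{-C|j|}$ for all $j\ne0$.
\end{lemma}

\begin{lemma}\label{sine}
Let $q_r<J\le q_{r+1}$, let $I\subset\Z$ be an interval with at most $J$ points, and let $j_0\in I$ minimize $\nt{x+j\alpha}$. Uniformly in $x\in\T$ and $I$,
\[
-\frac{2J}{q_r}\ln\frac{q_{r+1}}J-o(J)\le\sum_{j\in I\setminus\{j_0\}}\ln|2\sin\pi(x+j\alpha)|\le o(J).
\]
\end{lemma}

These are proved in Appendices \ref{A} and \ref{B}.

\subsection*{Wells}
It suffices to show that every sequence $k=N\to\infty$ has a subsequence along which our estimates hold. So we pass to subsequences freely, and the constants $c,C>0$ may depend on the subsequence. We write $X\lesssim Y$ for $X\le Ye^{o(N)}$, and $X\approx Y$ if also $Y\lesssim X$. We write $X\asymp Y$ if the ratio is bounded above and below. We work in a window $[-KN,KN]$, where the large constant $K$ is chosen in Section \ref{chain}.

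We say there is a \emph{ladder} if there are denominators $q=q_n$ with
\[
q\le CN,\qquad N\nt{q\alpha}\le e^{-cq}.
\]
Then we put $M=q$, and let $\Delta$ be the representative of $-q\alpha$ modulo $1$ closest to $0$. If no subsequence has a ladder, we put $M=N$.

The site $0$ is a \emph{well} of type $+$. With a ladder, so are all points of $q\Z$. If $\gamma\ne0$ and $\nt{\gamma+p\alpha}\le e^{-cM}$ for some $p=O(M)$ along a subsequence, then $p$ is a well of type $-$. With a ladder, so are all points of $p+q\Z$, and we take $0<p<q$. There are no other wells.

List the wells as $\dots<w_0=0<w_1<\cdots$. By Lemma \ref{apriori} they are at least $cM$ apart. For a well of type $\pm$, let $s_i$ be the real number of least modulus with $\theta+s_i+w_i\alpha\equiv\theta^\pm$, and put
\[
z_i=w_i+\nu^\pm,\qquad\phi_i=\phi^\pm(\cdot-w_i).
\]
Then $\phi_i$ is a solution at phase $\theta+s_i$, and $\phi_i(z_i)=1$. In the window, $|s_i|\le e^{-cM}$, and $d(w_i)\asymp|s_i|^\mu$ for $i\ne0$.

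For $j$ in the window we have
\begin{equation}\label{nonwell}
\begin{aligned}
\nt{j\alpha}&\ge e^{-o(M)}&&\text{unless $j$ is a well of type $+$},\\
\nt{\gamma+j\alpha}&\ge e^{-o(M)}&&\text{unless $j$ is a well of type $-$ (if $\gamma\ne0$)}.
\end{aligned}
\end{equation}
With a ladder, this follows from $\nt{j\alpha}\ge1/2q$ for $0<|j|<q$ and from $N|\Delta|\le e^{-cq}$. Without one, it follows from the bound $\nt{q_r\alpha}\ge e^{-o(q_r)}/N$, valid for all $q_r=O(N)$.

The same bounds show that the sum in Lemma \ref{sine} is $o(M)$ for intervals of length at most $q$ with a ladder, and of length $O(N)$ without one. Therefore, for any interval $I\not\ni0$ in the window,
\begin{equation}\label{prod}
\prod_{j\in I}d(j)=e^{o(|I|+M)}\prod_{w_i\in I}|s_i|^\mu .
\end{equation}

\section{Zero counting and the local structure}\label{zero}

In this section $n=\lfloor c_0M\rfloor$. Here $c_0<1$ is any constant so small that the wells are more than $10n$ apart.

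\begin{lemma}\label{count}
Let $Z\subset\T$ be the union, with multiplicities, of at most three orbit segments $\{x+j\alpha\}_{j\in I}$ with $|I|\le n$. Suppose that distinct points of $Z$ are at least $e^{-o(n)}$ apart. Suppose also that, for some fixed $\eta>0$, we have $\|A_n^{(r)}(\zeta)\|\le e^{(L-\eta)n}$ whenever $\zeta\in Z$ and $r$ is less than its multiplicity. Then $\#Z\le2n+o(n)$.
\end{lemma}

\begin{proof}
Suppose $\#Z\ge(2+c)n$. After dropping an endpoint of a segment, we may assume that $\#Z$ is even. Then $Q(z)=\prod_{\zeta\in Z}2\sin\pi(z-\zeta)$ is $1$-periodic.

On $|\operatorname{Im}z|=h$, unique ergodicity gives $|Q|=e^{\pi h\#Z+o(n)}$. So $\|A_n/Q\|\le e^{(L-c)n}$ there, by \eqref{up}.

Consider the circle of radius $\rho=e^{-\eta n/3}$ about a point of multiplicity $r\le3$. On it, Taylor's formula gives $\|A_n\|\le\rho^re^{Ln+o(n)}$, and Lemma \ref{sine} gives $|Q|\ge\rho^re^{-o(n)}$.

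Apply Cauchy's formula, with kernel $\pi\cot\pi(z-x)$, to $A_n/Q$ on the cylinder with these discs removed. The circles have total length $O(n\rho)$, and $|Q|\le e^{o(n)}$ on $\T$. We get $\|A_n(x)\|\le e^{(L-c)n}$ for all real $x$ at distance at least $n^{-2}$ from $Z$. The remaining $x$ have measure $O(1/n)$. This contradicts $\int_\T\ln\|A_n\|\ge nL$.
\end{proof}

For $0<\eta<1/4$ let $Z_\eta$ consist of the two segments $\{\theta^\pm-j\alpha:\eta n\le j\le(1-\eta)n\}$. If $\mu=2$, take the $\theta^+$ segment twice instead.

\begin{lemma}\label{nodes}
The set $Z_\eta$ satisfies the hypotheses of Lemma \ref{count}.
\end{lemma}

\begin{proof}
The separation follows from \eqref{nonwell}. Apply \eqref{three} to $\phi$ with $j=\nu^+$. For $a<0<b$ with $b-a=O(n)$ it gives
\begin{equation}\label{small}
|P_0(b,a)|\le e^{L\max(|a|,b)+o(n)}.
\end{equation}
The same holds at $\theta^-$. This proves the required bound on $A_n$.

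If $\mu=2$ we also need the first derivative. Let $2\theta+j_0\alpha\in\Z$. Since $v$ is even, $P_s(b,a)=P_{-s}(j_0-a,j_0-b)$. Take $a+b=j_0$ and $b=r=\lfloor\eta n/2\rfloor$. Then $P_s(b,a)$ and $P_s(b-1,a+1)$ are even in $s$, and $B(s):=P_s(b-1,a)=P_{-s}(b,a+1)$. These four numbers are, up to sign, the entries of a transfer matrix, so
\[
B(s)B(-s)=1+P_s(b,a)P_s(b-1,a+1).
\]
At $s=0$ the entries are at most $e^{Lr+o(n)}$ by \eqref{small}, and their second derivatives are at most $e^{2Lr+o(n)}$. Comparing coefficients of $s^2$ gives $|B'(0)|\le e^{3Lr/2+o(n)}$. So this matrix and its derivative are both at most $e^{3Lr/2+o(n)}$. It is a factor of each $A_n(\theta-j\alpha)$ in question, and hence $\|A_n'(\theta-j\alpha)\|\le e^{Ln-Lr/2+o(n)}$.
\end{proof}

We call the points $z_i$ \emph{nodes}. If there is no ladder, we add an outer node at each end of the window. It is the one of the two outermost sites at which $|P_0(\cdot,z)|$ is larger, where $z$ is the nearest node at a well.

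In the next two lemmas $s$ is complex and $|s|\le e^{-cM}$, with $c>0$ fixed but arbitrary. The estimates are uniform in the window.

\begin{lemma}\label{gap}
Let $z<z'$ be consecutive nodes. Then $|P_s(z',z)|=e^{L(z'-z)+o(M)}$. Every solution at phase $\theta+s$ satisfies, for $z\le k\le z'$,
\begin{equation}\label{tent}
\|\Phi(k)\|=e^{o(M)}\max\{|\varphi(z)|e^{-L(k-z)},\,|\varphi(z')|e^{-L(z'-k)}\}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that $\|A_n(\theta+s+j\alpha)\|=e^{Ln+o(M)}$ if $[j,j+2n]$ contains no well.

Otherwise the norm is at most $e^{(L-c)n}$ along a subsequence. By the bound on $A_n'$, we may take $s=0$. By \eqref{up}, such a bound then holds at $\theta+(j+i)\alpha$ for $0\le i\le5\eta n$, if $\eta$ is small. These points are $e^{-o(n)}$-separated from $Z_\eta$ by \eqref{nonwell}. Adding them to $Z_\eta$ gives $(2+\eta)n-O(1)$ points, contrary to Lemma \ref{count}.

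\emph{Step 2.} Call any limit of $\tau\mapsto M^{-1}\ln(\|\Phi(z+\tau M)\|/\|\Phi(z)\|)$ a \emph{profile} of the solutions $\varphi$. Profiles are $L$-Lipschitz by \eqref{up}.

Suppose two solutions have linear profiles with slopes $L$ and $-L$. Then the norm of their sum is, up to $e^{o(M)}$, the larger of the two norms. This is clear away from the crossing point, and follows there by continuity.

On each interval $[j,j+n]$ of Step 1, the two singular vectors of $A_n$ generate such a pair. Since $c_0$ is arbitrarily small, every profile is convex between $z$ and $z'$, with slopes $\pm L$. In particular, a profile that starts to grow keeps growing up to the next node.

\emph{Step 3.} Let $z=z_i$. The profile of $\phi_i$ is nonpositive, so it starts with slope $-L$ on each side of $z$. The Wronskian of $\phi_i$ and $P_{s_i}(\cdot,z)$ is $\pm1$, so the latter starts to grow on each side. Changing the phase by $O(e^{-cM})$ does not change this initial slope. At an outer node $z'$ the same argument applies on the inner side, with $P_0(\cdot,z)/P_0(z',z)$ in place of $\phi_i$.

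Hence $P_s(\cdot,z)$ grows at rate $L$ from $z$ to $z'$, and $P_s(\cdot,z')$ grows at rate $L$ from $z'$ to $z$. Suppose $|P_s(z',z)|$ were exponentially smaller than $e^{L(z'-z)}$. Then near $z'$ the first solution would be a multiple of the second, up to a negligible error. This is impossible, as their slopes are opposite. Now \eqref{tent} follows from \eqref{three} and Step 2.
\end{proof}

By \eqref{three}, the values $x_i=\varphi(z_i)$ of any solution at phase $\theta+s$ satisfy
\begin{equation}\label{rec}
a_ix_i=t_ix_{i-1}+t_{i+1}x_{i+1},\qquad
t_i=\frac1{P_s(z_i,z_{i-1})},\quad a_i=t_it_{i+1}P_s(z_{i+1},z_{i-1}).
\end{equation}
Taking $\varphi=\phi_i$ gives
\begin{equation}\label{res}
a_i(s_i)=t_i(s_i)\phi_i(z_{i-1})+t_{i+1}(s_i)\phi_i(z_{i+1}).
\end{equation}
Let $\sigma_i=a_i^{(\mu)}(s_i)/\mu!$.

\begin{lemma}\label{well}
Suppose there is more than one well. Then
\[
t_i(s)=t_i(0)(1+o(1)),\qquad|\sigma_i|=e^{o(M)},\qquad a_i^{(\mu)}(s)=\mu!\,\sigma_i(1+o(1)).
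\]
If $\mu=2$, then also $|a_i'(s_i)|\le e^{-Lq+o(q)}$.
\end{lemma}

\begin{proof}
By Lemma \ref{gap} and \eqref{up}, the functions $a_i(s)$ and $t_i(s)/t_i(0)$ are analytic and at most $e^{o(M)}$ on each disc $|s|\le e^{-cM}$. As $c$ is arbitrary, the same bound holds for each fixed derivative. It remains to bound $|\sigma_i|$ from below and to prove the last claim.

Let $\mu=2$, so that there is a ladder. By translation we may take $i=0$. Let $u$ equal $1$ at $z_0$, vanish outside $(z_{-1},z_1)$, and solve the equation between the nodes. Then $a_0=\sum_ju(j)((E-H_{\theta+s})u)(j)$. The function $(E-H_{\theta+s})u$ is supported on the nodes, where $\partial_su=0$. So
\[
a_0'(0)=-\sum_jv'(\theta+j\alpha)u(j)^2 .
\]
Let $\varphi$ be the even or the odd part of $\phi$ under $j\mapsto j_0-j$, chosen and scaled so that $\varphi(z_0)=1$. It is a solution, and the sum of $v'(\theta+j\alpha)\varphi(j)^2$ over $|j-j_0/2|\le q/2$ vanishes by symmetry. By \eqref{tent},
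\[
|u(j)|\le e^{-L|j|+o(q)},\qquad|u(j)-\varphi(j)|\le e^{-L(q-|j|)+o(q)}\qquad(z_{-1}\le j\le z_1).
\]
The bound on $a_0'(0)$ follows.

Now suppose that $|\sigma_i|\le e^{-cM}$ along a subsequence. By \eqref{res} and the last paragraph, all derivatives of $a_i$ at $s_i$ of order at most $\mu$ are exponentially small. So $|a_i(s)|\le\rho^{\mu+1}e^{o(M)}$ on the circle $|s-s_i|=\rho=e^{-c'M}$, if $c'$ is small.

Let $n/10\le j\le9n/10$, and take a solution with $\|\Phi(w_i-j)\|=1$. By \eqref{tent}, $|x_i|\le e^{Lj+o(M)}$ and $|t_ix_{i-1}|\le e^{-Lj+o(M)}$. Using \eqref{rec} and then \eqref{tent} again, we get
\[
\|A_n(\theta+s+(w_i-j)\alpha)\|\le e^{Ln+o(M)}\big(|a_i(s)|+e^{-Ln/5}\big).
\]
By Cauchy's estimate, the derivatives of $A_n$ of order at most $\mu$ are at most $\rho e^{Ln+o(M)}$ at $\theta^\pm-j\alpha$, where $\pm$ is the type of $w_i$. So we may add one more copy of this segment to $Z_{1/10}$. That gives $2.4n-O(1)$ points, contrary to Lemma \ref{count}.
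\end{proof}

With a ladder, translation by $q$ replaces $s_i$ by $s_i+\Delta$, and $a_i(s),t_i(s)$ by $a_i(s-\Delta),t_i(s-\Delta)$. So $\sigma_i$ depends only on the type of the well. Also, every $t_i(s)$ equals $t_1(0)$ or $t_2(0)$ up to a factor $1+o(1)$, according to the parity of $i$. In case (a) with two wells per period, the reflection $j\mapsto p-j$ gives $a_1(s)=a_0(s_1-s)$. Hence
\begin{equation}\label{sign}
\sigma_1=-\sigma_0 .
\end{equation}

\section{The chain of resonant sites}\label{chain}

We write $X\ll Y$ if $X/Y\to0$ under (H1), and if $|X/Y|\le e^{-cM}$ under (H2). Under (H1), $\phi^\pm\to0$, and with a ladder all $|\sigma_i|$ are equal. Under (H2), the ratios $\sigma_i/\sigma_j$ and the values of $\phi^\pm$ at distance $O(M)$ are at most $e^{o(M)}$. In both cases, multiplication by these quantities preserves $\ll$.

\subsection*{Reduction}
Suppose there is a ladder, and let $D=\max(|s_1|,|\Delta|)$. If $D/|\Delta|$ is bounded, we keep all wells.

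If $D/|\Delta|\to\infty$, there are two wells per period and $\mu=1$. Call $i$ \emph{light} if $|s_i|\le D/4$. We delete the neighbors of the light wells and keep the rest. Both $|s_{i+1}-s_i|$ and $|s_{i+3}-s_i|$ equal $D(1+o(1))$. So light wells are kept, and no two adjacent wells are deleted.

Eliminating the deleted values from \eqref{rec} gives
\begin{equation}\label{red}
\tilde a_ix_i=\tilde t_i^-x_{i^-}+\tilde t_i^+x_{i^+},
\end{equation}
where $i^\pm$ are the neighboring kept wells. Across a deleted well $j$ the new hopping term is $t_jt_{j+1}/a_j$. Also $\tilde a_i$ is $a_i$ minus a term $t_{\max(i,j)}^2/a_j$ for each deleted neighbor $j$.

\begin{lemma}\label{dom}
Suppose there is a ladder. Let $i$ be kept, $|s|\le|\Delta|/4$ and $|s-s_i|\ge c|\Delta|$. Then
\[
\tilde a_i(s)=\sigma_i(s-s_i)^\mu(1+o(1)),\qquad\tilde t_i^\pm(s)\ll\tilde a_i(s).
\]
If $\mu=1$ and $|s_i|\le|\Delta|/4$, then on the whole disc $|s|\le|\Delta|/4$,
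\begin{equation}\label{star}
\tilde a_i'(s)=\sigma_i(1+o(1)),\qquad\tilde t_i^\pm(s)\ll\sigma_i\Delta .
\end{equation}
If $j$ is deleted, then $a_j(0)=-\sigma_js_j(1+o(1))$.
\end{lemma}

\begin{proof}
Let $t=\max(|t_1(0)|,|t_2(0)|)$ and $\sigma=|\sigma_0|$. We first show that
\begin{equation}\label{weak}
t\ll\sigma D^\mu .
\end{equation}
Under (H2), this follows from \eqref{prod} and from $\Pi(j)\ge e^{c|j|}$ at $j=w_{\pm1}$. Under (H1), \eqref{res} gives $a_i(s_i)=o(t)$, so Lemma \ref{well} gives $|a_{\pm1}(0)|\le C\sigma D^\mu+o(t)$. Write \eqref{rec} for $\phi$ at $i=\pm1$, where $x_0=1$ and the other values are $o(1)$. We get $t=o(\sigma D^\mu)+o(t)$, which is \eqref{weak}.

By \eqref{res}, $a_i(s_i)\ll\sigma D^\mu$. If $\mu=2$, then also $|a_i'(s_i)|\le te^{o(q)}=o(\sigma|\Delta|)$. When $D/|\Delta|$ is bounded, the lemma now follows from Lemma \ref{well}.

Let $D/|\Delta|\to\infty$. For a deleted $j$ and $|s|\le D/3$, we have $|s-s_j|\asymp D$, and so $a_j(s)=\sigma_j(s-s_j)(1+o(1))$. Hence the new hopping terms and the corrections to $a_i$ are $\ll\sigma D$ on this disc. This proves the lemma for the kept wells that are not light.

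For a light well, Cauchy's estimate gives $\tilde a_i'=\sigma_i(1+o(1))$ on $|s|\le D/4$. Both hopping terms have order $|t_1t_2/(\sigma_{i+1}D)|$. We claim that
\begin{equation}\label{weak2}
t_1t_2\ll\sigma^2\Delta D .
\end{equation}
Under (H2), this follows from \eqref{prod} and $\Pi(q)\ge e^{cq}$. Under (H1), put $\tau=|t_1t_2|/(\sigma D)$. Equation \eqref{red} for $\phi_2$ gives $\tilde a_2(\Delta)=o(\tau)$, so $|\tilde a_2(0)|\le2\sigma|\Delta|+o(\tau)$. Then \eqref{red} for $\phi$ at $i=2$ gives $\tau=o(\sigma|\Delta|)+o(\tau)$, which is \eqref{weak2}.

Finally, \eqref{red} for $\phi_i$ gives $\tilde a_i(s_i)\ll\sigma\Delta$ at every light well, and the lemma follows.
\end{proof}

With a ladder, at most one positive well in the window has $s_i=o(\Delta)$, and it has type $-$. Passing to a subsequence, we may assume that either there is one such well with $w_i=O(N)$, or the positive wells have $|s_i|\ge c|\Delta|$ in every window. In the first case we denote its index by $*$. It is kept.

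Without a ladder, let $*=1$ if there is a positive well. We then put $\Delta=e^{-c'N}$ with $c'$ small, and regard \eqref{rec} as \eqref{red}. Thus $s_*=o(\Delta)$ and \eqref{star} hold at $*$ in all cases.

\subsection*{Propagation}
Let $0\le a<b$ be kept nodes such that $*$ is not strictly between them. Take $s=0$, or any $|s|\le|\Delta|/4$ if $*$ exists. For kept $i$ with $a<i<b$, every solution satisfies
\begin{equation}\label{prop}
\begin{gathered}
x_i=X(a,i)x_a+X(b,i)x_b,\\
X(a,i)=\prod_{a<j\le i}\Big(\frac{\tilde t_j^-}{\tilde a_j}(1+o(1))\Big),\qquad
X(b,i)=\prod_{i\le j<b}\Big(\frac{\tilde t_j^+}{\tilde a_j}(1+o(1))\Big).
\end{gathered}
\end{equation}
The products are over kept $j$, and every factor is $\ll1$. To see this, take a solution with $x_b=0$. The ratios $\rho_j=x_j/x_{j^-}$ obey $\rho_j=\tilde t_j^-/(\tilde a_j-\tilde t_j^+\rho_{j^+})$, so $|\rho_j|\le1$ by downward induction and Lemma \ref{dom}. The other term is symmetric.

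At $s=0$, Lemmas \ref{gap}, \ref{well}, \ref{dom} and \eqref{prod} give
\begin{equation}\label{size}
|X(a,i)|=e^{o(w_i-w_a)}\frac{\Pi(w_a)}{\Pi(w_i)},\qquad
|X(b,i)|=e^{o(w_b-w_i)}\frac{\Pi(w_i-1)}{\Pi(w_b-1)} .
\end{equation}

We now choose $K$ so that the last kept node $e$ of the window has no influence. Let $J=\lceil N/M\rceil$, and set
\[
\xi=e^{-N},\qquad\xi=\frac{|t_1|}{|\sigma_0||J\Delta|^\mu},\qquad\text{or}\qquad
\xi=\frac{|t_1t_2|}{|\sigma_0\sigma_1|\,J|\Delta|\,(|s_1|+J|\Delta|)},
\]
when there is no ladder, one well per period, or two wells per period, respectively. By \eqref{weak} and \eqref{weak2}, $\xi\ll1$.

With a ladder, we may assume that $|s_1/J\Delta|$ is bounded or tends to infinity. Fix $K_0$ so that $[0,K_0N]$ contains $[0,6N]$, the next three wells if there are any, and $w_*$. In the bounded case we also require $|s_j|\ge J|\Delta|$ for $w_j\geq K_0N$. Call the wells in $[0,K_0N]$ \emph{inner}.

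At an inner well, each factor in \eqref{prop} is at least $\xi^C$, and so is $|\tilde t_*^-/(\sigma_*\Delta)|$. Beyond $K_0N$, the factors of each period have product at most $C\xi$. So a product of inner factors is at least $\xi^{CJ}$, while the product from $e$ to an inner well is at most $\xi^{cKJ}$. These last exponents $C,c$ do not depend on $K$. Without a ladder the same comparison is immediate from Lemma \ref{gap}.

The values $\phi(z_e)$ and $\phi_*(z_e)$ are bounded under (H1). Under (H2) they are polynomial in $N$, and $\xi^J\le e^{-cN}$. We fix $K$ so large that the terms containing them are $o(1)$ times any product of inner factors.

From now on $x_i=\phi(z_i)$, $\psi=P_0(\cdot,z_0)$ and $y_i=\psi(z_i)$.

\begin{lemma}\label{amp}
Let $i>0$ be an inner kept well, $l=w_i$, and $m=w_*$.
\begin{itemize}
\item[(i)] If $*$ is absent or $i\ge*$, then $|x_i|\approx1/\Pi(l)$ and $x_i=o(1)$. If $i<*$, then $x_i$ is the sum of a direct term of size $\approx1/\Pi(l)$ and an echo of size $\approx\Pi(l-1)/\Xi(m)$.
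\item[(ii)] If $*$ is absent or $i\le*$, then $|y_i|\approx\Pi(l-1)$. If $i>*$, then $y_i$ is the sum of a direct term of size $\approx\Pi(l-1)$ and an echo of size $\approx\Xi(m)/\Pi(l)$.
\item[(iii)] The ratio of the echo to the direct term is multiplied by $o(1)$ at each step away from $*$.
\end{itemize}
Without a ladder, $|y_e|\approx\Pi(z_e-1)$ at the outer node.
\end{lemma}

\begin{proof}
If $*$ is absent, (i) follows from \eqref{prop} with $a=0$ and $b=e$.

Suppose $*$ exists. Substitute \eqref{prop} on both sides of $*$ into \eqref{red}. For any solution $\varphi$ at phase $\theta+s$ with $|s|\le|\Delta|/4$, we get
\[
\hat a(s)\varphi(z_*)=\tau(s)\varphi(z_0)+\tau_e(s)\varphi(z_e).
\]
The coefficients are analytic, and $\hat a-\tilde a_*\ll\sigma_*\Delta$ and $\tau\ll\sigma_*\Delta$. By \eqref{star} and Cauchy's estimate, $\hat a'=\sigma_*(1+o(1))$ and $\tau'\ll\sigma_*$ on $|s|\le|\Delta|/8$. For $\varphi=\phi$ and $\varphi=\phi_*$ the last term is $o(\tau(0))$, by the choice of $K$. By \eqref{size},
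\begin{equation}\label{tau}
|\tau(0)/(\sigma_*s_*)|=e^{o(m)}/\Pi(m).
\end{equation}

Take first $\varphi=\phi_*$ and $s=s_*$. Under (H1), $\phi_*(z_0)=o(1)$. Under (H2), $\phi_*(z_0)$ is polynomial in $m$, while $|\tau(s_*)|\le e^{-cm}|\sigma_*s_*|$. Indeed, \eqref{tau} gives this bound for $\tau(0)$, and $|\tau'|\le e^{-cm}|\sigma_*|$ because $\tau/(\sigma_*\Delta)$ is a product of at least $cm/M$ factors $\ll1$. In both cases $\hat a(s_*)=o(\sigma_*s_*)+o(\tau(0))$, and so
\[
\hat a(0)=-\sigma_*s_*(1+o(1))+o(\tau(0)).
\]
Next take $\varphi=\phi$ and $s=0$. Then $\hat a(0)x_*=\tau(0)(1+o(1))$. Under (H1), $x_*=o(1)$, which forces $\tau(0)=o(\sigma_*s_*)$. Under (H2) this is already known. Therefore
\[
x_*=-\frac{\tau(0)}{\sigma_*s_*}(1+o(1))\ll1,\qquad|x_*|\approx1/\Pi(m).
\]
For $i<*$ we have $x_i=X(0,i)+X(*,i)x_*$. For $i>*$ we have $x_i=X(*,i)x_*(1+o(1))$. Now (i) follows from \eqref{size}.

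For (ii), note that $y_0=0$ and $y_{0^+}=1/\tilde t_0^+$. If $*$ is not strictly between $0$ and $i$, then \eqref{prop} gives $y_{0^+}=X(i,0^+)y_i$, with $X(i,i)=1$. So $|y_i|\approx\Pi(l-1)$. In the same way, $|P_0(z_i,z_*)|\approx\Pi(l-1)/\Pi(m)$ for $i>*$. By \eqref{three},
\[
y_i=\frac{P_0(z_i,z_*)}{x_*}+\frac{y_*x_i}{x_*},
\]
which proves (ii). At the outer node the second term is negligible for large $K$. Claim (iii) holds because every factor in \eqref{prop} is $o(1)$.
\end{proof}

\section{Decaying solutions and transfer matrices. Proof of Theorems \ref{T1} and \ref{T2}}\label{proof}

Let $k=N$ and $\Psi(k)=(\psi(k),\psi(k-1))^T$. The Wronskian of $\phi$ and $\psi$ is $\pm1$, and $\|U(k)\|\lesssim1$. So $\|A_k\|\approx\|\Psi(k)\|$. Together with \eqref{asU} and \eqref{asA} we prove
\begin{align}
\|U(k)\|&\lesssim\sup_{j\ge k}\Pi(j)^{-1},&\Pi(k)^{-1}&\lesssim\sup_{j\ge k}\|U(j)\|,\label{envU}\\
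\|A_k\|&\lesssim\max_{0\le j\le k}\Pi(j),&\Pi(k)&\lesssim\max_{0\le j\le k}\|A_j\|.\label{envA}
\end{align}

\subsection*{Case 1: $M=o(N)$}
There is a ladder. Put $\Lambda=-q^{-1}\ln\xi$, so that $0\le\Lambda\le L+o(1)$. By \eqref{prod} and Stirling's formula, for $0\le l\le K_0N$,
\[
\Pi(l)\approx e^{\Lambda l}\quad(l<w_*),\qquad\Pi(l)\approx d_*e^{\Lambda l}\quad(l\ge w_*),
\]
where $d_*=d(w_*)$ and $\Pi(w_*)\gtrsim1$. If $*$ is absent, the first formula always applies.

The values at two consecutive kept nodes determine a solution nearby up to factors $e^{O(q)}\approx1$. By Lemma \ref{amp}(iii), the direct term and the echo cannot cancel at both nodes. Hence, for $0\le l\le2N$,
\begin{equation}\label{dense}
\begin{aligned}
\|U(l)\|&\approx\max\{e^{-\Lambda l},\ \Pi(w_*)^{-1}e^{-\Lambda|l-w_*|}\},\\
\|A_l\|&\approx\begin{cases}e^{\Lambda l},&l\le w_*,\\ \max\{d_*e^{\Lambda l},\ e^{\Lambda(2w_*-l)}\},&l>w_*.\end{cases}
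\end{aligned}
\end{equation}
If $*$ is absent, these read $\|U(l)\|\approx e^{-\Lambda l}$ and $\|A_l\|\approx e^{\Lambda l}$. This gives \eqref{envU} and \eqref{envA}.

If $*$ is absent or $d_*\approx1$, then clearly $f(k)\approx e^{-\Lambda k}$ and $g(k)\approx e^{\Lambda k}$. Otherwise $d_*\le e^{-cN}$, while $d(j)\approx1$ at all other positive sites of the window. Then $w_*\succeq l$ for all such $l$. If $m\succeq l$ and $m\ne w_*$, the interval from $l$ to $m$ avoids $w_*$, so the term $(l,m)$ in $f$ or $g$ is $\lesssim$ the term $(l,l)$.

Thus, by \eqref{dense} and \eqref{up}, every term of $f(k)$ is $\lesssim\|U(k)\|$, and every term of $g(k)$ is $\lesssim\|A_k\|$. The terms with $l=k$ give the reverse bounds. The restriction $m\le3l$ is harmless, because for $w_*>3k$ the second entry for $\|U(k)\|$ in \eqref{dense} is $\lesssim e^{-\Lambda k}$. So $\|U(k)\|\approx f(k)$ and $\|A_k\|\approx g(k)$.

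\subsection*{Case 2: $M\asymp N$}
There are boundedly many wells in the window, and we identify each well with its node. There are two possibilities.
\begin{itemize}
\item[(A)] There is a ladder and $D/|\Delta|\to\infty$. The even wells are light, the odd ones are deleted, and $*$ is absent. The \emph{sources} of a positive odd well are its positive neighbors.
\item[(B)] No well is deleted. If $*$ exists, it is the \emph{source} of every other positive well.
\end{itemize}
In (A), a deleted well has $x_i=(t_ix_{i-1}+t_{i+1}x_{i+1})/a_i(0)$, and likewise for $y_i$. Together with Lemmas \ref{dom} and \ref{amp}, this gives the same description in both cases, at each inner well $l>0$:
\begin{itemize}
\item $\phi(l)$ is a direct term of size $1/\Pi(l)$, plus an echo of size $\Pi(l-1)/\Xi(m)$ if $l$ has a source $m>l$;
\item $\psi(l)$ is a direct term of size $\Pi(l-1)$, plus an echo of size $\Xi(m)/\Pi(l)$ if $l$ has a source $m<l$.
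\end{itemize}
Let $F(l)$ and $G(l)$ be the larger of the sizes in the first and second line. Put $F(0)=1$ and $G(0)=0$. At an outer node put $F=0$ and $G=\Pi(z_e-1)$. We record three facts.

\emph{Fact 1.} Let $l=w_i$ have a source $m$. Then $m\succeq l$, since $d(m)$ is $o(1)$ times $d(j)$ at the other wells from $l$ to $m$. By \eqref{weak}, $|t_i|,|t_{i+1}|\lesssim d(l)$. It follows that an echo is $\lesssim$ the value of the solution at its source, and that $F\lesssim1$.

\emph{Fact 2.} Let $m\succeq l$ be positive wells. Then $\Pi(l-1)/\Xi(m)\lesssim F(l)$ if $m\ge l$, and $\Xi(m)/\Pi(l)\lesssim G(l)$ if $m\le l$.

Indeed, for consecutive kept wells other than $0$ and $*$,
\[
\Xi(w_{i^+})/\Xi(w_i)\approx|\tilde a_i\tilde a_{i^+}|/|\tilde t_i^+|^2\gtrsim1 .
\]
Let $m\ne l$. In (B), either $m$ is the source, or the interval from $l$ to $m$ avoids $w_*$. In (A), $m$ must be an even well. So this monotonicity compares $\Xi(m)$ with $\Xi$ at $l$ or at the source of $l$ on that side.

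\emph{Fact 3.} If the source satisfies $m>3l$, then the echo in $\phi(l)$ is $o(1)$ times the direct term.

In (A) we must have $l=p$ and $m=q$. The ratio is then $t_2x_2/t_1$, and both $t_2/t_1$ and $x_2$ are $o(1)$. In (B), $|s_j|\asymp|\Delta|$ for $0<j<*$, and the map $j\mapsto*-j$ preserves the pattern of the $t_j$. So $|X(*,i)|$ equals $|X(0,*-i)|$ up to a factor that is bounded under (H1) and $e^{o(M)}$ under (H2). Since $*-i>i$, we get $X(*,i)\ll X(0,i)$.

\emph{Comparison with $f$ and $g$.} Let $w\le k<w'$ be consecutive nodes. We claim that
\begin{equation}\label{comp}
\max_{l\in\{w,w'\}}F(l)e^{-L|k-l|}\lesssim f(k)\lesssim\max_lF(l)e^{-L|k-l|},
\end{equation}
where the last maximum is over the inner wells and the outer node, and that the same holds for $G$ and $g$.

For the left inequality, wells with $0<l\le2k$ are covered by Facts 1 and 3. The term $l=m=1$ of $f(k)$ is $\approx e^{-Lk}$. It covers the well $0$ and, since $F\lesssim1$, any $w'>2k$. For $G$ and $w'>2k$, the direct term contributes $\approx\Pi(k)$, which is the term $l=m=k+1$ of $g(k)$. An echo at $w'$ from $m\le w$ is dominated by the term $(w,m)$, since $\Pi(w')\gtrsim\Pi(w)$ and $w'-k\ge k-w$.

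For the right inequality, take a term with $m\succeq l$. Suppose first that $m$ is not a well. Then there is no well from $l$ to $m$. By \eqref{prod}, the term is dominated by the direct term at the preceding well (for $f$) or at the next node (for $g$). If $m$ is a well, move $l$ toward $m$ to the first well. By \eqref{prod} this does not decrease the term, up to $e^{o(N)}$. Now apply Fact 2.

\emph{Upper bounds.} These follow from \eqref{tent} and \eqref{comp}. The value of $\phi$ at an outer node is negligible by the choice of $K$.

\emph{Lower bounds.} We treat $\phi$; the argument for $\psi$ is the same. Let $l=w_i$ attain the right side of \eqref{comp}. If $|x_i|\approx F(l)$, then \eqref{up} gives $\|U(k)\|\gtrsim f(k)$.

Otherwise we may assume $|x_i|\le e^{-cN}F(l)$, and we say that $l$ is \emph{cancelled}. Then $l$ has a source $m$, and the echo equals minus the direct term up to a factor $1+o(1)$. So $\Xi(m)\approx\Xi(l)$, and $m\le3l$ by Fact 3. Moreover,
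\[
|t_ix_{i-1}|\approx|t_{i+1}x_{i+1}|\approx d(l)F(l).
\]
In (A) this is the formula for $x_i$. In (B), the direct term dominates at the neighbor farther from $*$, by Lemma \ref{amp}(iii), and \eqref{rec} gives the other neighbor.

By \eqref{tent}, $\|U(j)\|\gtrsim d(l)F(l)e^{L|j-l|}$ up to the neighboring nodes. By Fact 1 this range includes $|j-l|\le\frac1{2L}\ln\frac1{d(l)}$, and this radius is at most $l/2+o(N)$. Beyond it we use \eqref{up}. Therefore
\[
\|U(k)\|\gtrsim f(k)\min\{1,\ d(l)e^{2L|k-l|}\}.
\]
If $d(l)\le e^{-\varepsilon l}$, then $l$ is an $\varepsilon$-tie, and the minimum is at least $\chi_\varepsilon(k)$. If not, the minimum is $\gtrsim e^{-2\varepsilon k}$, because it is less than $1$ only when $l\le2k+o(N)$. This proves \eqref{asU} and \eqref{asA}.

A positive well has a source only if there are two wells per period. That requires $\beta>0$, $\delta>0$ and $\gamma\ne0$. This proves the last sentence of Theorem \ref{T1}.

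\emph{Envelopes.} By \eqref{tent} and Fact 1, $\|U(k)\|$ is $\lesssim$ the largest of $1/\Pi(k)$, $1/\Pi(w')$, and $1/\Pi(m)$ for sources $m>k$. Conversely, $1/\Pi(k)\approx e^{-L(k-w)}/\Pi(w)\lesssim\|U(k)\|$ unless $w$ is cancelled. In that case $1/\Pi(w)$ is the size of the echo, which is $\lesssim\|U(m)\|$ at the source $m>k$. This proves \eqref{envU}. The proof of \eqref{envA} is the same, using $\Pi(k)\approx e^{-L(w'-k)}\Pi(w'-1)$ and sources $m\le k$.

\begin{proof}[Proof of Theorem \ref{T2} and Corollary \ref{C}]
The formula for $\max\|A_j\|$ follows from \eqref{envA}. Since $\|U(k)\|\lesssim1$ under either hypothesis, and $\phi$ is bounded under (H1), \eqref{envU} gives $L\ge R$. It also shows that the decay rate is exactly $L-R$.

If $L>R$, both $\|U(j)\|$ and $1/\Pi(j)$ lie between $e^{-Cj}$ and $e^{-cj}$ for large $j$. So both suprema over $j\ge k$ are attained at some $j\le Ck$, and \eqref{envU} gives the last formula.

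Spectrally almost every energy has a polynomially bounded solution, by Schnol's theorem \cite{Ber}. This gives localization where $L>R$. Where $L<R$ we have excluded eigenvalues. There is no absolutely continuous spectrum where $L>0$, for any $\theta$, by the Ishii--Pastur theorem and the phase independence proved in \cite{LS}.
\end{proof}

\begin{remark}\label{unif}
For the AMO with fixed $\lambda>1$ and $\alpha$, the bound \eqref{up} is uniform over the spectrum. Under (H2), the data entered the proof only through a constant $B$ such that
\[
\nt{2\theta}\ge1/B,\qquad\Pi(j)\ge e^{|j|/B}/B,\qquad|\phi(j)|\le B(1+|j|),\qquad\phi(\nu^+)=1 .
\]
So $\theta$, $E$ and $\phi$ may vary with $N$ subject to these bounds. All estimates are therefore uniform for fixed $B$. In particular, $|\phi(j)|\le Ce^{-c|j|}$ with uniform constants.
\end{remark}

\section{Interference. Proof of Theorem \ref{T3}}\label{interf}

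For small $\kappa>0$ let $\Theta$ be the compact set of $\theta$ such that
\begin{equation}\label{Th}
\nt{2\theta+j\alpha}\ge\kappa e^{-0.9L|j|}\quad\text{for all }j\in\Z.
\end{equation}
By Lemma \ref{sine}, $\Pi(j)\ge e^{(0.1L-5\beta-o(1))|j|}$ uniformly on $\Theta$. So Corollary \ref{C} and Remark \ref{unif} apply on $\Theta$.

Call $\theta$ \emph{good} if all the inequalities \eqref{Th} are strict and $\inf_j(1+j^2)\nt{2\theta+j\alpha}>0$. Almost every phase is good for some $\kappa$. Fix a good $\theta_0$ and an eigenfunction $\phi_{\theta_0}$, with eigenvalue $E_0$ and $\phi_{\theta_0}(\nu^+)=1$. We find the required phase arbitrarily close to $\theta_0$.

\emph{Step 1: continuation of the eigenfunction.} For $\theta\in\Theta$ let $u_n$ be an orthonormal eigenbasis, with eigenvalues $E_n$. Given $\eta>0$, weak continuity of spectral measures gives, for $\theta$ close to $\theta_0$,
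\[
\sum_{|E_n-E_0|<\eta}u_n(\nu^+)^2\ge\tfrac12\|\phi_{\theta_0}\|^{-2}.
\]
Also $\sum_n\sum_j(1+|j|)^{-2}u_n(j)^2\le3$. So for some $n$ with $|E_n-E_0|<\eta$, the function $\phi_\theta=u_n/u_n(\nu^+)$ satisfies $|\phi_\theta(j)|\le B(1+|j|)$, with $B$ independent of $\theta$ and $\eta$.

Let $\eta\to0$ as $\theta\to\theta_0$. By Remark \ref{unif} and the simplicity of $E_0$, we get $\phi_\theta\to\phi_{\theta_0}$ in $\ell^2$. Hence $\langle\phi_\theta,\phi_{\theta'}\rangle\ge1/2$ on $\Theta\cap I$, for a small closed interval $I$ about $\theta_0$.

It follows that the two eigenvalues differ by at most $C|\theta-\theta'|$. So the Wronskian of $\phi_\theta$ and $\phi_{\theta'}$ is at most $C|\theta-\theta'|$. As they agree at $\nu^+$,
\begin{equation}\label{lip}
|\phi_\theta(j)-\phi_{\theta'}(j)|\le Ce^{C|j|}|\theta-\theta'| .
\end{equation}

\emph{Step 2: a family of resonant phases.} Let $\theta_1$ be a good phase in the interior of $I$, and let $\rho>0$ be small. Take a large denominator $q$ with $|\Delta|=e^{-(\beta+o(1))q}$. There is an integer $r$ with $0.72\beta q\le Lr\le0.78\beta q$ such that
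\[
\nt{r\alpha-2\theta_1}<\rho,\qquad\nt{(r+j)\alpha}>2\kappa e^{-0.9L|j|}\quad\text{for }\rho^{-1/3}<|j|\le q^{1/2}.
\]
Indeed, by equidistribution at least $c\rho q$ values of $r$ satisfy the first condition. The points $r\alpha$ are $1/2q$-separated, so each $j$ excludes at most $1+Cqe^{-0.9L|j|}$ of them.

Consider the interval of $\theta$ near $\theta_1$ given by $2\theta\equiv r\alpha-s$, where
\[
s\Delta>0,\qquad e^{-0.6\beta q}\le|s|\le e^{-0.4\beta q}.
\]
On it, \eqref{Th} holds strictly for all $|j|\le q^2$. For $|j|\le\rho^{-1/3}$ this is because $\theta_1$ is good and $\rho$ is small. For $\rho^{-1/3}<|j|\le q^{1/2}$ it follows from the choice of $r$. For $q^{1/2}<|j|\le q^2$ we have $\nt{2\theta+j\alpha}\ge1/4q$ unless $r+j\in q\Z$. In that case $|j|\ge r$ and $\nt{2\theta+j\alpha}\ge|s|/2>\kappa e^{-0.9Lr}$.

The conditions with $|j|>q^2$ remove a set of measure at most $e^{-cq^2}$. So the good phases are $e^{-cq^2}$-dense in this interval.

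\emph{Step 3: cancellation.} Put $N=p=q-r$. For the good phases of Step 2 we are in case (A) of Section \ref{proof}, with $s_1=s+\Delta$. By \eqref{rec},
\[
a_1(0)x_1=t_1(1+Y),\qquad Y=t_2x_2/t_1 .
\]
By \eqref{prop}, Lemma \ref{dom} and \eqref{sign},
\[
Y=\frac{t_2^2}{a_1(0)\tilde a_2(0)}(1+o(1))=-\frac{t_2^2}{\sigma_0^2s\Delta}(1+o(1))=-\frac{e^{-2Lr+\beta q+o(q)}}{|s|}.
\]
So $Y\to0$ at one end of the interval and $Y\to-\infty$ at the other. By \eqref{lip} and Lemma \ref{gap}, $Y$ is $e^{Cq}$-Lipschitz in $\theta$ on the good phases. Hence some good $\theta$ has $|1+Y|\le e^{-q^{3/2}}$. For this $\theta$ the value $x_1$ is superexponentially small, and \eqref{tent} and \eqref{prod} give
\[
\|U(p)\|\approx e^{-Lp}\approx d(p)/\Pi(p),\qquad d(p)<e^{-\beta p/3}.
\]

\emph{Step 4.} Let $\Theta'$ be the closure of the set of good phases in the interior of $I$. For each $n$, consider the $\theta\in\Theta'$ for which some $p\ge n$ satisfies
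\[
d(p)<e^{-\beta p/3},\qquad\|U(p)\|<e^{p/n}d(p)/\Pi(p).
\]
This set is open in $\Theta'$ by \eqref{lip}, and dense by Steps 2 and 3. By Baire's theorem these sets have a common point. Since $f(p)\ge1/\Pi(p)$, the theorem follows. \qed

\section{Potentials without symmetry. Proof of Theorem \ref{T4}}\label{noneven}

We need a second phase $\theta^-$ at which $E$ is an eigenvalue, with $\theta-\theta^-$ Diophantine with respect to $\alpha$. We use \cite[Theorem 1.1]{GJ}: for any real analytic $v$ and almost every $\theta$, the spectrum of $H_\theta$ in $\{E\in\mathcal S:L(E)>\beta\}$ is pure point.

The pairs $(\theta,E)$ with $E\in S$ an eigenvalue of $H_\theta$ form a Borel set with countable sections. We apply the theorems of Lusin--Novikov and Lusin. Outside a null set of $\theta$, this set is a countable union of graphs $E=e_i(\theta)$ over compact sets. Along each graph, $e_i$ and a normalized eigenfunction $\phi_\theta$ are continuous. We have
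\[
(e_i(\theta')-e_i(\theta))\langle\phi_{\theta'},\phi_\theta\rangle=\langle\phi_{\theta'},(H_{\theta'}-H_\theta)\phi_\theta\rangle .
\]
So, by Whitney's theorem, $e_i$ extends to a $C^1$ function whose derivative on the graph is
\[
m(\theta,E)=\sum_jv'(\theta+j\alpha)\phi_\theta(j)^2 .
\]

Let $\mu_\theta$ be the spectral measure of $\delta_0$, so that $\mathcal N=\int\mu_\theta\,d\theta$ is the density of states measure. An $\mathcal N$-null set contains no eigenvalue of $H_\theta$, for almost every $\theta$. We may therefore discard Lebesgue null subsets of $S$. By Sard's theorem, we discard the critical values of all $e_i$.

By cyclicity of the trace per unit volume,
\[
0=\int\frac d{d\theta}\langle\delta_0,H_\theta^{n+1}\delta_0\rangle\,d\theta=(n+1)\int v'(\theta)\langle\delta_0,H_\theta^n\delta_0\rangle\,d\theta .
\]
So the signed measure $\int v'(\theta)\mu_\theta\,d\theta$ has zero moments, and it vanishes. For Borel $B\subset S$, expand in eigenfunctions and shift $\theta$ by $j\alpha$ in the $j$th term of $m$. This gives
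\[
\int\!\!\int_Bm(\theta,E)\,d\mu_\theta(E)\,d\theta=\int v'(\theta)\mu_\theta(B)\,d\theta=0 .
\]
Take for $B$ the set of remaining energies over which $m$ has only one given sign on the graphs. We get $\mathcal N(B)=0$. Thus, outside an $\mathcal N$-null set of energies, each graph point $(\theta,E)$ has a partner $(\theta^-,E)$ with the opposite sign of $m$.

There are countably many pairs of local inverse branches $\theta(E),\theta^-(E)$ with opposite slopes. For each pair, $\gamma(E)=\theta(E)-\theta^-(E)$ is $C^1$ with nonzero derivative. So $\gamma(E)$ is Diophantine with respect to $\alpha$ for Lebesgue almost every $E$.

For such $E$ we have $\delta=0$ and $R=\beta<L$, so (b) and (H2) hold. Section \ref{proof} gives $\|U(k)\|=f(k)e^{o(k)}$ and $\|A_k\|=g(k)e^{o(k)}$, and likewise on the negative side.

Finally, $f$ and $g$ depend only on $\alpha$, $\gamma$ and $L$. Both Theorem \ref{T1} and \cite[Theorem 2.1]{JL18} apply to the AMO with coupling $e^L$ and phase $\pm\gamma/2$. Hence $f=f_0e^{o(k)}$ and $g=g_0e^{o(k)}$. \qed

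\appendix
\section{A Gordon-type bound. Proof of Lemma \ref{apriori}}\label{A}

Under (H2), $\Pi(j)\ge c$ and $d\le4$, so $d(j)\ge c(4e^L)^{-|j|}$.

Under (H1) we use the classical arguments of \cite{Go,JS}; compare \cite[Lemmas 4.3 and 4.4]{HWY}. Let $\varphi=\phi^\pm(\cdot-j)$, using only the sign $+$ if $\gamma=0$. This is an $\ell^2$ solution at a phase whose distance from $\theta$ is $\rho=\nt{\theta-\theta^\pm+j\alpha}$.

Summing the increments of the Wronskian of $\phi$ and $\varphi$ shows that it is $O(\rho)$ everywhere. So $\Phi(0)=bU(0)+O(\rho)$, where $b\to0$ as $|j|\to\infty$. Therefore $\Phi(j)=bU(j)+O(\rho e^{C|j|})$. But $\|\Phi(j)\|$ is a positive constant. Hence $\rho\ge ce^{-C|j|}$ for large $|j|$, and the lemma follows. \qed

\section{Sine products. Proof of Lemma \ref{sine}}\label{B}

This is a variant of \cite[Lemma 9.7]{AJ}. For small $\rho_0>0$ let $u(x)=\ln|2\sin(\pi\max(\nt x,\rho_0))|$. This function is continuous, its mean tends to $0$ with $\rho_0$, and
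\[
u(x)-\ln^+(\rho_0/\nt x)\le\ln|2\sin\pi x|\le u(x).
\]
Unique ergodicity controls the sums of $u$, which gives the upper bound.

Let $n(\rho)$ be the number of $j\in I$ with $\nt{x+j\alpha}\le\rho$. The points $x+j\alpha$ are $1/2q_{r+1}$-separated, so $n(\rho)-1\le4\rho q_{r+1}$. Splitting $I$ into at most $2J/q_r$ blocks of length at most $q_r$ gives $n(\rho)\le8\rho J+2J/q_r$. Hence
\[
\sum_{j\ne j_0}\ln^+\frac{\rho_0}{\nt{x+j\alpha}}=\int_0^{\rho_0}(n(\rho)-1)^+\frac{d\rho}\rho
\le8\rho_0J+\frac{2J}{q_r}\Big(1+\ln\frac{2q_rq_{r+1}}J\Big).
\]
Letting $J\to\infty$ and then $\rho_0\to0$ gives the lower bound. \qed

\end{document}
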